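\documentclass{amsart}
\usepackage{amssymb,amsmath,mathrsfs}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\JS}{\mathcal{Z}}
\newcommand{\K}{\mathscr{K}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\tor}{\mathrm{tor}}
\newcommand{\cl}[1]{\langle #1\rangle}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Noncommutative Solenoids of Arbitrary Rank}
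\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Latr\'emoli\`ere and Packer classified the twisted group C*-algebras of $\Z[1/N]^2$ up to *-isomorphism. We classify the twisted group C*-algebras of all countable Abelian groups, simple or not, up to *-isomorphism and up to Morita equivalence. For a torsion-free group, the invariant is $K$-theory with its trace and unit, viewed as a module over the exterior algebra of the symmetrizer group, and we compute it from the multiplier. This covers noncommutative solenoids of every dimension and all nonsimple noncommutative tori. We also exhibit a six-dimensional noncommutative torus which is not isomorphic to its opposite algebra.
\end{abstract}
\maketitle

\section{Introduction}

The classification of twisted group C*-algebras of Abelian groups began with $\Z^2$. Rieffel \cite{Rieffel} and Pimsner and Voiculescu \cite{PV} showed that an irrational rotation algebra is determined by the range of its trace on $K_0$, and Yin \cite{Yin} gave a $K$-theoretic treatment of rational angles. For $\Z^n$, Elliott \cite{Elliott} computed the $K$-theory and the Chern character. The rational noncommutative tori were classified in \cite{DEKR} (see also \cite{Chirvasitu}), some further families in \cite{Brenken}, and the simple ones by Phillips \cite{Phillips}. Elliott and Li \cite{EL} then classified the twisted group C*-algebras of finitely generated Abelian groups up to Morita equivalence. They raised the problem of extending their theorem to countable groups, and they recorded as a long-standing open question whether every noncommutative torus is isomorphic to its opposite algebra.

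Beyond finitely generated groups, Latr\'emoli\`ere and Packer \cite[Theorem 4.2]{LP} classified up to *-isomorphism the noncommutative solenoids $C^*(\Q_N^2,\sigma)$, where $\Q_N=\Z[1/N]$. For $N$ prime, the irrational ones were classified up to Morita equivalence by Lu \cite{Lu} and, in terms of $\mathrm{GL}_2(\Q_N)$-orbits, by Carrillo Rouse, Guillaume and Renault \cite{CGR}. Floricel and Melanson \cite{FM} obtain isomorphism criteria for simple inductive limits of noncommutative tori from the Elliott invariant. To our knowledge, there has been no general isomorphism theorem for algebras which are neither simple nor of type I, even when the group is $\Z^n$.

In this paper we remove all restrictions on the countable Abelian group and on the multiplier. Our main result, Theorem (\ref{main}), decides both *-isomorphism and Morita equivalence. The datum which must be added to the Elliott invariant is the action of the center on $K$-theory. For torsion-free groups, the resulting invariant is an explicit subgroup of an exterior algebra. It shows in particular that the question about opposite algebras has a negative answer, as we prove in Theorem (\ref{opposite}).

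\begin{definition}
Let $\sigma$ be a multiplier of a countable Abelian group $G$, and let $W_g$ ($g\in G$) be the canonical unitaries of $C^*(G,\sigma)$. The \emph{form} of $\sigma$ is the alternating biadditive map $\theta:G\times G\to\R/\Z$ given by $W_gW_h=e^{2\pi i\theta(g,h)}W_hW_g$. The \emph{symmetrizer} of $\sigma$ is $S=\{g\in G:\theta(g,\cdot)=0\}$. When $G$ is torsion-free, we call $C^*(G,\sigma)$ a \emph{noncommutative solenoid}, whose rank is the rank of $G$.
\end{definition}

For simple algebras, our theorem can also be deduced from the classification of simple nuclear C*-algebras which absorb the Jiang--Su algebra $\JS$; see \cite{CGSTW}. The new case is that of a continuous field with infinite-dimensional fibers over $\widehat S$, a space which may have any dimension. We treat it by adapting to these fields the trace-kernel method of Schafhauser \cite{Schafhauser} and of Carri\'on, Gabe, Schafhauser, Tikuisis and White \cite{CGSTW}. Two further ingredients are needed: an exhaustion by subfields which are Morita equivalent to trivial fields, and a choice of determinants compatible with the center.

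The second section collects what we need about multipliers. The third describes the structure of the algebras and computes their $K$-theory. The fourth constructs isomorphisms over the center, and the last one contains the classification and its consequences. We leave open the question of the smallest dimension in which a noncommutative torus can differ from its opposite.

\section{Multipliers of countable Abelian groups}

Two multipliers are cohomologous exactly when they have the same form \cite{Kleppner}. After rescaling the $W_g$, we may therefore assume that $s\mapsto W_s$ is a group morphism on $S$.

\begin{notation}
We write $A=C^*(G,\sigma)$, $X=\widehat S$ and $C=C^*(S)=C(X)$. We denote by $\tau$ the canonical trace of $A$ and by $\gamma$ the dual action of $\widehat G$. A \emph{$C$-algebra} is a unital C*-algebra $P$ containing $C$ unitally in its center. Its fiber at $x\in X$ is denoted by $P_x$. Traces and tracial maps are extended to matrices without normalization.
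\end{notation}

Recall that a $C$-linear *-morphism is injective, respectively surjective, if and only if it is so on every fiber. The following proposition is standard.

\begin{proposition}\label{fibers}
The center of $A$ is $C$. The fibers $A_x$ are simple and mutually isomorphic, and each has a unique tracial state $\tau_x$. The formula $E(a)(x)=\tau_x(a_x)$ defines a conditional expectation $E:A\to C$, through which every tracial state factors. If $S$ is torsion-free, then all tracial states agree on $K_0(A)$.
\end{proposition}

\begin{proof}
The center is read off from Fourier coefficients. Each $A_x$ is a twisted group C*-algebra of $G/S$ with trivial symmetrizer, so it is simple with a unique trace \cite{Slawny}. The dual action permutes the fibers transitively, and $E$ is its average over $S^\perp$. An extreme tracial state is multiplicative on $C$, so it factors through a fiber, and hence through $E$. Thus all tracial states factor through $E$. For a projection $p$ over $A$, the continuous function $E(p)$ takes its values in the countable group $\tau_x(K_0(A_x))$, which does not depend on $x$. It is therefore constant if $X$ is connected, that is, if $S$ is torsion-free.
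\end{proof}

Torsion in $S$ can be split off. Let $S_\tor$ be the torsion subgroup of $S$, and let $A^0$ be the quotient of $A$ by the relations $W_s=1$ for $s\in S_\tor$. This is a twisted group C*-algebra of $G/S_\tor$, with torsion-free symmetrizer $S/S_\tor$.

\begin{proposition}\label{torsion}
We have $A\cong C(\widehat{S_\tor})\otimes A^0$.
\end{proposition}

\begin{proof}
The restriction map $\widehat G\to\widehat{S_\tor}$ is an open surjection of compact metric spaces with zero-dimensional range. It has a continuous section $\omega\mapsto\chi_\omega$ by Michael's selection theorem \cite{Michael}. Let $\pi:A\to A^0$ be the quotient map. Then $a\mapsto(\pi(\gamma_{\chi_\omega}(a)))_\omega$ is $C(\widehat{S_\tor})$-linear and bijective on each fiber.
\end{proof}

The next lemma provides noncommuting central sequences. For $g\in G$, let $\beta_g=e^{2\pi i\theta(g,\cdot)}\in\widehat G$.

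\begin{lemma}\label{sequences}
If $G/S$ is infinite, then there are $c\in(0,1)$ and sequences $(g_n)$, $(h_n)$ in $G$ such that $\beta_{g_n}\to1$, $\beta_{h_n}\to1$ and $\beta_{h_n}(g_n)\to e^{2\pi ic}$.
\end{lemma}

\begin{proof}
Let $U$ be an open neighborhood of $1$ in $\widehat G$, and set $Y=\beta^{-1}(U)$. It suffices to find $g,h\in Y$ with $|\beta_h(g)-1|>1/2$. Suppose there are none.

Let $K$ be the closure of $\beta(G)\cong G/S$. Since $\beta(Y)$ is dense in $U\cap K$, each $g\in Y$ defines a character of $K$ which is within $1/2$ of $1$ on $U\cap K$. Bessel's inequality for the indicator function of $U\cap K$ shows that there are finitely many such characters. Two elements of $G$ define the same character of $K$ exactly when they agree modulo $S$. Hence $\beta(Y)$ is finite, and so is $U\cap K$. The compact group $K$ is then finite, a contradiction.
\end{proof}

\section{The twisted group $C^*$-algebras}

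In this section and the next, $S$ is torsion-free.

\begin{definition}
A $C$-algebra $P$ is a \emph{block} if there are a full projection $e\in M_k(P)$ and a unital C*-subalgebra $D\subseteq eM_k(P)e$ such that:
\begin{enumerate}
\item multiplication is an isomorphism $C\otimes D\to eM_k(P)e$,
\item $D$ is separable, nuclear and satisfies the UCT, and $K_*(D)$ is finitely generated and free.
\end{enumerate}
\end{definition}

We shall use the theorem of Elliott and Li \cite[Theorem 3.1]{EL} that every noncommutative torus is Morita equivalent to $C(\T^r)\otimes D_0$ for some $r\geq0$ and some simple noncommutative torus $D_0$, possibly $\C$.

\begin{lemma}\label{block}
Let $F$ be a countable Abelian group with a multiplier $\sigma$ whose symmetrizer $Z$ contains $S$. If $F/S$ is finitely generated and $Z/S$ is torsion-free, then $P=C^*(F,\sigma)$ is a block. If $Z=S$, one can take for $D$ a simple noncommutative torus.
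\end{lemma}

\begin{proof}
Choose a finitely generated $F_0$ with $F=F_0+S$, and set $S_0=F_0\cap S$ and $R=C^*(F_0,\sigma)$. The symmetrizer $Z_0$ of $F_0$ satisfies $Z_0/S_0\cong Z/S$. Hence $Z_0=S_0\oplus Z_1$ with $Z_1$ free.

We claim that $R$ is Morita equivalent to a noncommutative torus (compare \cite[Section 5]{EL}). Suppose that $g\in F_0$ has prime order $p$. Rescale $W_g$ so that $W_g^p=1$, and let $e_g=p^{-1}\sum_{j=0}^{p-1}W_g^j$. Since $g\notin Z_0$, the $p$ spectral projections of $W_g$ are conjugate, so $e_g$ is full. Moreover $e_gW_he_g=0$ unless $h\in g^\perp=\{h:\theta(g,h)=0\}$. Thus $e_gRe_g$ is a twisted group C*-algebra of $g^\perp/\Z g$, whose torsion subgroup is smaller than that of $F_0$. The center is unchanged, so the new symmetrizer is again torsion-free. The claim follows by induction.

By the theorem of Elliott and Li, there is a full projection $e\in M_k(R)$ such that $eM_k(R)e$ is the tensor product of its center $C^*(Z_0)e$ and a simple noncommutative torus $D_0$. So $eM_k(R)e=C^*(S_0)\otimes D$, where $D=C^*(Z_1)\otimes D_0$. Since $CR$ spans a dense subspace of $P$, multiplication maps $C\otimes D$ onto $eM_k(P)e$. For $x\in X$, the map $R_{x|S_0}\to P_x$ is an isomorphism of twisted group C*-algebras of $F_0/S_0=F/S$. So multiplication is injective on each fiber.
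\end{proof}

\begin{definition}\label{regular}
A $C$-algebra $B$ is \emph{regular} if:
\begin{enumerate}
\item $B$ is $\JS$-stable, and is the closure of an increasing sequence of $C$-subalgebras which are blocks,
\item each $B_x$ is simple with a unique tracial state $\tau_x$, and $E(b):x\mapsto\tau_x(b_x)$ is continuous for all $b\in B$,
\item the groups $\tau_x(K_0(B_x))$ all lie in one countable subgroup of $\R$,
\item the group $E(K_0(B))$, which consists of constants by (3), is dense in $\R$.
\end{enumerate}
\end{definition}

A regular algebra is separable and nuclear. As in Proposition (\ref{fibers}), its tracial states factor through $E$. An element which is nonzero in every fiber is full; in particular every nonzero projection $p\in M_n(B)$ is full. The corner $pM_n(B)p$ is again regular. Indeed, if $(P_m)$ are the blocks, we may assume that $p\in M_n(P_m)$ for large $m$. It is full there for large $m$, and then $pM_n(P_m)p$ is a block. The other conditions pass directly to full corners.

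\begin{theorem}\label{structure}
If $G/S$ is infinite, then $A=C^*(G,\sigma)$ is regular.
\end{theorem}

For finitely generated $G$, the $\JS$-stability is due to Enstad and Vilalta \cite[Theorem 4.11]{EV}; see also \cite{Omland} for simple algebras.

\begin{proof}
Conditions (2) and (3) follow from Proposition (\ref{fibers}).

Let $A_\infty=\ell^\infty(A)/c_0(A)$. By Lemma (\ref{sequences}), the sequences $(W_{g_n})$ and $(W_{h_n})$ define a unital *-morphism from the rotation algebra $A_c$ into $A_\infty\cap A'$. Reindexing gives infinitely many commuting such morphisms, hence a unital *-morphism $A_c^{\otimes\infty}\to A_\infty\cap A'$. The algebra $A_c$ contains unitally a subhomogeneous algebra without characters: it is one if $c$ is rational, and otherwise we use \cite{EE}. The infinite tensor power of any separable unital algebra with this property is $\JS$-stable \cite[Theorem 1.1]{DT}. So $\JS$ embeds unitally in $A_\infty\cap A'$. By \cite[Theorem 2.2]{TW}, there is an isomorphism $A\to A\otimes\JS\cong A\otimes\JS^{\otimes\infty}$ approximately unitarily equivalent to $a\mapsto a\otimes1$. Such an isomorphism is $C$-linear.

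Let $r\in A_c$ be a Rieffel projection, on which every tracial state takes the value $c$. Let $p\in A$ be a nonzero projection, and lift $pr\in A_\infty$ to projections $p_n$. For a free ultrafilter $\omega$, the map $b\mapsto\lim_\omega\tau(pb_n)$ is a trace of norm $\tau(p)$ on $A_c$. Hence $\lim_\omega\tau(p_n)=c\tau(p)$. So $A$ has nonzero projections of arbitrarily small trace, which gives (4).

It remains to exhaust $A\otimes\JS^{\otimes\infty}$ by blocks. Let $S\subseteq F\subseteq G$ with $F/S$ finitely generated. Choose $g_1,\dots,g_k\in G$ such that each nonzero torsion element of $F/S$ pairs nontrivially with some $g_j$ under $\theta$. Set
\[
F'=(F\times 0)+\textstyle\sum_{j}\Z\,(g_j,e_j)\subseteq G\times\Z^k,
\]
where $(e_j)$ is the standard basis, and pull $\sigma$ back to $G\times\Z^k$. Then $F'/S\cong F/S\oplus\Z^k$, and no nonzero torsion element of this group pairs trivially with all of $F'$. By Lemma (\ref{block}), the subalgebra $C^*(F',\sigma)$ of $A\otimes C(\T^k)$ is a block. It contains $C^*(F,\sigma)\otimes1$. A space-filling curve gives unital embeddings $C(\T^k)\subseteq C([0,1])\subseteq\JS$, so we may regard it as a subalgebra of $A\otimes\JS$.

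Now choose such groups $F_1\subseteq F_2\subseteq\cdots$ with union $G$, so that $F_{n+1}$ contains the elements $g_j$ used for $F_n$. Let $P_n\cong C^*(F_n',\sigma)\otimes\JS^{\otimes(n-1)}$ be generated by the first $n-1$ copies of $\JS$ and by $C^*(F_n',\sigma)$, embedded using the $n$-th copy. Each $P_n$ is a block, and
\[
P_n\subseteq C^*(F_{n+1},\sigma)\otimes\JS^{\otimes n}\subseteq P_{n+1}.
\]
So the $P_n$ increase and have dense union.
\end{proof}

We turn to $K$-theory. For a torsion-free Abelian group $F$, the ring $K_*(C^*(F))$ is the exterior algebra $\Lambda F$ graded by parity, and $K_*(C^*(F)\otimes D)=\Lambda F\otimes K_*(D)$ for every $D$. For a $C$-algebra $P$, the multiplication map $C\otimes P\to P$ thus makes $K_*(P)$ a graded $\Lambda S$-module. For $s\in S$ and a projection $p$, we have $s\cdot[p]=[W_sp+1-p]$. Products of two odd classes depend on the sign of the Bott generator, which we fix in the next proof.

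For a real alternating form $\Theta$ on a real vector space, we define an operator on the exterior algebra by
\[
\partial_\Theta(v_1\wedge\dots\wedge v_n)=\sum_{i<j}(-1)^{i+j-1}\Theta(v_i,v_j)\,v_1\wedge\cdots\widehat{v_i}\cdots\widehat{v_j}\cdots\wedge v_n .
\]
For $n$ even, the degree zero part of $\exp(\partial_\Theta)(v_1\wedge\dots\wedge v_n)$ is the Pfaffian of $(\Theta(v_i,v_j))$. The next theorem is Elliott's computation of the Chern character \cite{Elliott}, with the module structure added. We include a derivation to fix the conventions.

\begin{theorem}\label{Ktheory}
Let $G$ be torsion-free. For each finitely generated subgroup $F$, choose a real alternating form $\Theta_F$ on $F$ lifting $\theta$, and set
\[
\K(G,\theta)=\bigcup_F\exp(\partial_{\Theta_F})\,\Lambda F\ \subseteq\ \Lambda(G\otimes\R).
\]
There is an isomorphism of graded groups $\ch:K_*(A)\to\K(G,\theta)$ such that $\ch[1]=1$ and $\ch(s\cdot y)=s\wedge\ch(y)$ for $s\in S$. For $y\in K_0(A)$, the degree zero part of $\ch(y)$ is $\tau(y)$.
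\end{theorem}

\begin{proof}
Extend traces by zero to $K_1$. A product of two odd classes is the image of a class of rank zero in $K^0(\T^2)$, so every trace vanishes on it. Hence $\tau(s\cdot y)=0$ for all $y$, and traces are multiplicative on external products.

Let $\Delta:A\to C^*(G)\otimes A$ be given by $W_g\mapsto g\otimes W_g$, and set $\ch=(\id\otimes\tau)\circ\Delta_*$. The claims about the unit and the degree zero part are immediate. Since $\Delta(W_s)=(s\otimes1)(1\otimes W_s)$, we have $\Delta_*(s\cdot y)=(s\otimes1+1\otimes s)\cdot\Delta_*(y)$. So $\ch(s\cdot y)=s\wedge\ch(y)$.

The map $\ch$ commutes with inclusions of subgroups. It thus suffices to prove injectivity and compute the range for $A_\Theta=C^*(F,e^{\pi i\Theta})$, with $F$ free of finite rank. The algebras $A_{t\Theta}$, $t\in[0,1]$, form a continuous field whose evaluation maps are isomorphisms in $K$-theory \cite{Elliott}. We get isomorphisms $\mu_\Theta:\Lambda F\to K_*(A_\Theta)$, which are natural for form-preserving group morphisms and compatible with external products. Set $t_\Theta=\tau\circ\mu_\Theta$, and let $d:\Lambda F\to\Lambda F\otimes\Lambda F$ be induced by the diagonal map. The diagonal map pulls $\Theta\oplus\Theta'$ back to $\Theta+\Theta'$, so
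\[
\ch\circ\mu_\Theta=(\id\otimes t_\Theta)\circ d,\qquad t_{\Theta+\Theta'}=(t_\Theta\otimes t_{\Theta'})\circ d .
\]
By coassociativity, $\Theta\mapsto\ch\circ\mu_\Theta$ turns sums into products of operators on $\Lambda(F\otimes\R)$.

For $F=\Z^2$, the number $t_\Theta(e_1\wedge e_2)$ is a continuous additive function of $c=\Theta(e_1,e_2)$. Together with $1$, it generates $\Z+c\Z$ when $c$ is irrational \cite{Rieffel,PV}. So it equals $\pm c$, with a constant sign, and we choose the Bott generator which makes this sign positive. Then $\ch\circ\mu_\Theta=1+\partial_\Theta=\exp(\partial_\Theta)$ whenever $\Theta$ is pulled back from $\Z^2$. Every form is a sum of such forms, and the operators $\partial_\Theta$ commute. Hence $\ch\circ\mu_\Theta=\exp(\partial_\Theta)$ in general.
\end{proof}

\begin{example}\label{solenoid}
The form of a multiplier of $\Q_N^d$ is given by real sequences $\alpha^{ij}$, for $i<j$, with $N\alpha^{ij}_{n+1}\equiv\alpha^{ij}_n$ modulo $\Z$, through $\theta(N^{-k}e_i,N^{-l}e_j)=\alpha^{ij}_{k+l}$. Then $\K$ is the increasing union of the groups $\exp(\partial_{\Theta_n})\Lambda(N^{-n}\Z^d)$, where $\Theta_n(N^{-n}e_i,N^{-n}e_j)=\alpha^{ij}_{2n}$.
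\end{example}

\section{Morphisms over the center}

The purpose of this section is to classify regular $C$-algebras.

\begin{notation}
Let $B$ be regular, and let $\iota:B\to B_\infty=\ell^\infty(B)/c_0(B)$ be the inclusion. The map $E$ induces a tracial map $E:B_\infty\to C_\infty$. We set $J=\{b\in B_\infty:E(b^*b)=0\}$ and $B^\infty=B_\infty/J$, with quotient map $q$. Thus $B^\infty$ is the uniform tracial sequence algebra of $B$, and $E$ descends to a faithful map on it. We denote by $D^\dagger$ the algebra $D$ with a new unit adjoined. A *-morphism from $D$ to a unital algebra is \emph{unitizably full} if its unital extension sends each nonzero element of $D^\dagger$ to a full element.
\end{notation}

We rely on the following known results, none of which assumes simplicity.

\begin{enumerate}
\item[(T1)] \cite[Proposition 3.2, Theorem 4.5]{Rordam}, \cite{Haagerup}. Let $B$ be unital, exact and $\JS$-stable, and let $a,b$ be positive matrices over $B$, with $b$ full. If $d_\rho(a)<d_\rho(b)$ for every tracial state $\rho$, where $d_\rho(a)=\lim_n\rho(a^{1/n})$, then $a\precsim b$ in the sense of Cuntz.

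\item[(T2)] \cite{HS}. Let $E$ be a bounded tracial map from a unital C*-algebra $R$ to a Banach space. If $e^{2\pi ih_1}\cdots e^{2\pi ih_r}=1$ in $M_n(R)$, then $\sum_jE(h_j)\in E(K_0(R))$.

\item[(T3)] \cite[Theorem A and Section 2]{CETW}. Let $B$ be unital, separable, nuclear and $\JS$-stable, with $T(B)\neq\emptyset$. The limit traces have dense convex hull in $T(B^\infty)$. For $D$ separable and nuclear, each continuous affine map $T(B^\infty)\to T(D)$ is induced by a *-morphism $D\to B^\infty$, unique up to unitary equivalence.

\item[(T4)] \cite[Sections 5 and 7]{CGSTW}, building on \cite{EK}. Let $R$ be separable and unital, with a stable, $\JS$-stable ideal $I$. Let $D$ be separable and nuclear, and let $\zeta:D\to R/I$ be unitizably full. Then the extension of $D$ by $I$ pulled back along $\zeta$ is absorbing, and every *-morphism lifting $\zeta$ is absorbing as a map into $M(I)$. Together with $KK$-existence and $\JS$-stable $KK$-uniqueness, this gives:
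\begin{enumerate}
\item[(a)] if the extension has class zero in $KK^1(D,I)$, then $\zeta$ lifts to a *-morphism into $R$;
\item[(b)] given a lift $\psi$, each element of $KK(D,I)$ is the class $[\varphi,\psi]$ of a Cuntz pair, for some lift $\varphi$;
\item[(c)] if $[\varphi,\psi]=0$, then $\varphi\otimes1$ and $\psi\otimes1$ are approximately unitarily equivalent in $R\otimes\JS$.
\end{enumerate}

\item[(T5)] \cite[Theorem 4.3]{Gabe}. Let $A$ be separable and $B$ unital, and let $\varphi:A\to B_\infty$ be a *-morphism. Suppose that $\varphi$ is unitarily equivalent to $\eta^*\circ\varphi$ for every $\eta:\N\to\N$ tending to infinity, where $\eta^*(b_n)=(b_{\eta(n)})$. Then $\varphi$ is unitarily equivalent to a *-morphism into $B$.
\end{enumerate}

Recall also that approximately unitarily equivalent maps from a separable algebra to $M_l(B_\infty)$ are unitarily equivalent, by a diagonal argument. In the following lemmas, $B$ is regular. The first two adapt arguments of \cite{Schafhauser,CGSTW}.

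\begin{lemma}\label{tracial}
Let $D$ be unital, separable and nuclear, and let $t:D\to C_\infty$ be a positive tracial linear map with $t(1)\leq l$.
\begin{enumerate}
\item There is a *-morphism $\zeta:D\to M_l(B^\infty)$ with $E\circ\zeta=t$, unique up to unitary equivalence.
\item If $t(1)\leq l-1$ and $t(d^*d)$ is invertible for all $d\neq0$, then $\zeta$ is unitizably full.
\item The map $E:K_0(B^\infty)\to(C_\infty)_{\mathrm{sa}}$ is bijective, and $K_1(B^\infty)=0$.
\item We have $\R\subseteq E(K_0(B_\infty))$.
\end{enumerate}
\end{lemma}

\begin{proof}
Limit traces factor through $E$. By (T3), the tracial states of $M_l(B^\infty)$ are therefore the maps $l^{-1}\mu\circ E$, for $\mu$ a state of $C_\infty$. Extend $t$ to $D^\dagger$ by sending the new unit to $l$. We obtain (1) by applying (T3) to $D^\dagger$, to $M_l(B)$ and to the map $l^{-1}\mu\circ E\mapsto l^{-1}\mu\circ t$.

For (2), it suffices to show that a positive contraction $b\in M_l(B^\infty)$ with $E(b)\geq3c>0$ is full. Lift $b$ to positive contractions $b_n$ with $E(b_n)\geq2c$, so that $E((b_n-c/l)_+)\geq c$. Fix $m>l/c$. By (T1), we have $1_l\precsim(b_n-c/l)_+^{\oplus m}$. So there are isometries $v_n$ with $v_n^*b_n^{\oplus m}v_n\geq c/l$, and $b$ is full.

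The statement on $K_0$ in (3) is the case $D=\C$ of (1). Let $u\in M_l(B^\infty)$ be unitary. Apply (1) to $C(\T^2)$, with $t(z^mw^n)=E(u^m)$ if $n=0$, and $t(z^mw^n)=0$ otherwise. We obtain commuting unitaries $u'$ and $v$. By uniqueness for $C(\T)$, the unitary $u'$ is conjugate to $u$, and $u'v$ is conjugate to $v$. Hence $[u]=0$.

Finally, two applications of (T1) show that a class in $K_0(B)$ with trace in $(0,1)$ is the class of a projection in $B$. Since $E(K_0(B))$ is dense, each number in $(0,1)$ is the value of $E$ on a projection in $B_\infty$. This gives (4).
\end{proof}

Two *-morphisms $\varphi,\psi:D\to M_l(B_\infty)$ which agree modulo $M_l(J)$ induce a graded map $\delta(\varphi,\psi):K_*(D)\to K_*(J)$. Its composition with $K_*(J)\to K_*(B_\infty)$ is $\varphi_*-\psi_*$. On $K_1$ it is $[u]\mapsto[\varphi^\dagger(u)\psi^\dagger(u)^*]$.

\begin{lemma}\label{lifts}
Let $D$ be separable and nuclear, satisfy the UCT, and have finitely generated free $K$-theory. Let $\zeta:D\to M_l(B^\infty)$ be unitizably full.
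\begin{enumerate}
\item If the range of $\zeta_*$ lies in the range of $q_*$, then $\zeta$ lifts to a *-morphism into $M_l(B_\infty)$.
\item Given a lift $\psi$, each graded morphism $K_*(D)\to K_*(J)$ equals $\delta(\varphi,\psi)$ for some lift $\varphi$.
\item Two lifts with $\delta(\varphi,\psi)=0$ are unitarily equivalent.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $a=(a_n)\in M_l(J)$ with $a_n\geq0$, and let $\varepsilon>0$. Since $\|E(a_n)\|\to0$, (T1) gives $(a_n-\varepsilon)_+\precsim(\varepsilon-a_n)_+$ for large $n$. Hence there is $y\in M_l(J)$ such that $y^*y=(a-2\varepsilon)_+$ and $yy^*$ is orthogonal to $y^*y$. This is the stability criterion of Hjelmborg and R{\o}rdam \cite{HR}. Also, since $B$ is $\JS$-stable, each separable subalgebra of $M_l(B_\infty)$ commutes with a unital copy of $\JS$.

Starting from any separable subalgebra, adjoin such a copy of $\JS$, together with such elements $y$ for a countable dense set of pairs $(a,\varepsilon)$, and iterate. The result is a separable unital $\JS$-stable algebra $R\subseteq M_l(B_\infty)$ whose ideal $I=R\cap M_l(J)$ is stable and $\JS$-stable. The algebra $D^\dagger$ has a countable set of nonzero elements meeting every nonzero closed ideal. So, for $R$ large enough, $\zeta$ is unitizably full as a map into $R/I$.

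The $K$-groups of $J$, $B_\infty$ and $B^\infty$ are the direct limits of those of $I$, $R$ and $R/I$. Since $K_*(D)$ is finitely generated and free, the data and the hypothesis of each assertion descend to some such $R$. By the UCT, elements of $KK^*(D,I)$ are the same as morphisms of $K$-groups.

In (1), the boundary maps of the pulled back extension vanish, so (T4a) applies. Assertion (2) follows from (T4b). For (3), use (T4c) and the *-morphism $R\otimes\JS\to M_l(B_\infty)$ given by a unital copy of $\JS$ commuting with $R$.
\end{proof}

To describe $K_1(J)$ we use a variant of Thomsen's determinant invariant \cite{Thomsen}.

\begin{definition}
Let $R$ be $B$ or $B_\infty$. We denote by $L(R)$ the quotient of the stable unitary group $U_\infty(R)$ by the normal subgroup of all products $e^{2\pi ih_1}\cdots e^{2\pi ih_r}$, with $h_j$ self-adjoint and $\sum_jE(h_j)\in\R1$. The class of $u$ is denoted by $\cl u$. If $u$ is a unitary in a corner with unit $e$, we write $\cl u$ for $\cl{u+1-e}$.
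\end{definition}

The group $L(R)$ is Abelian. Indeed, the commutator of $u$ and $v$ equals that of $u\oplus u^*\oplus1$ and $v\oplus1\oplus v^*$, and the first of these is a product of exponentials. So $\cl\cdot$ is additive on direct sums and invariant under conjugation by isometries. We have $\cl{e^{2\pi ih}}=\cl{e^{2\pi iE(h)}}$, and these elements form the kernel of the natural surjection $L(R)\to K_1(R)$. For $s\in S$, the formula
\[
s*[p]=\cl{W_sp+1-p}
\]
defines a group morphism $K_0(R)\to L(R)$ which lifts multiplication by $s$.

The next lemma is the analogue of the computation of $K_1(J)$ for simple algebras in \cite{CGSTW}.

\begin{lemma}\label{KJ}
The natural maps $K_0(J)\to\ker(q_*)\subseteq K_0(B_\infty)$ and $K_1(J)\to L(B_\infty)$ are isomorphisms.
\end{lemma}

\begin{proof}
The first statement follows from $K_1(B^\infty)=0$.

The second map is well defined because $E$ vanishes on $J$. Let $y=[p]-[p']\in K_0(B^\infty)$, and let $h,h'$ be self-adjoint lifts of $p,p'$. The boundary of $y$ is $\operatorname{Exp}(y)=[e^{2\pi ih}e^{-2\pi ih'}]$, whose image in $L(B_\infty)$ is $\cl{e^{2\pi iE(y)}}$. By Lemma (\ref{tracial})(3), these images exhaust the kernel of $L(B_\infty)\to K_1(B_\infty)$, and $K_1(J)\to K_1(B_\infty)$ is onto. So our map is onto.

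Let $u$ be a unitary in $1+M_n(J)$ with $\cl u=0$. Then $[u]=\operatorname{Exp}(y)$ for some $y$. Thus $u$ is the product of $e^{2\pi ih}e^{-2\pi ih'}$ and of exponentials of matrices over $J$. Compare this with a factorization witnessing $\cl u=0$. By (T2) and Lemma (\ref{tracial})(4),
\[
E(y)\in\R+E(K_0(B_\infty))=E(K_0(B_\infty)).
\]
By Lemma (\ref{tracial})(3), $y$ lies in the range of $q_*$. Hence $[u]=0$.
\end{proof}

We now fix regular $C$-algebras $A$ and $B$, and an isomorphism $\kappa:K_*(A)\to K_*(B)$ of graded $\Lambda S$-modules such that $\kappa[1]=[1]$ and $E\circ\kappa=E$ on $K_0$. A $C$-linear *-morphism necessarily respects the operations $s*$. We must therefore lift $\kappa$ to $L$ in a way which respects them too.

\begin{lemma}\label{lambda}
There is an isomorphism $\lambda:L(A)\to L(B)$ lifting $\kappa$ on $K_1$, such that $\lambda\cl{e^{2\pi ig}}=\cl{e^{2\pi ig}}$ for $g\in C_{\mathrm{sa}}$, and $\lambda(s*y)=s*\kappa(y)$ for $s\in S$ and $y\in K_0(A)$.
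\end{lemma}

\begin{proof}
We claim that if $\cl{e^{2\pi ig}}=\sum_js_j*[p_j]$ in $L(A)$, then $g$ is constant. After adding a constant to $g$, we have
\[
\prod_j(W_{s_j}p_j+1-p_j)=\prod_ke^{2\pi ih_k},\qquad\sum_kE(h_k)=g .
\]
Let $\xi:S\to\R$ be a group morphism, and set $x_t=e^{2\pi it\xi}\in X$ for $t\in\R$. In the fiber at $x_t$, the left-hand side is $\prod_j\exp(2\pi it\xi(s_j)p_j)$. By (T2), the continuous function
\[
t\longmapsto g(x_t)-t\sum_j\xi(s_j)E(p_j)
\]
takes its values in the countable group of Definition (\ref{regular}), so it is constant. Since $g$ is bounded, $g(x_t)=g(x_0)$ for all $t$. The characters $e^{2\pi i\xi}$ form a subgroup of $X$ which separates the points of the torsion-free group $S$, so they are dense in $X$. This proves the claim.

Thus $V=C_{\mathrm{sa}}/\R$ embeds in $L(A)$ as the kernel of $L(A)\to K_1(A)$, and it meets the subgroup generated by the elements $s*y$ trivially. Since $V$ is divisible, it has a complement containing this subgroup. We obtain a decomposition $L(A)=V\oplus K_1(A)$ in which $s*y=(0,s\cdot y)$. Decompose $L(B)$ in the same way, and set $\lambda=\id_V\oplus\kappa$.
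\end{proof}

\begin{definition}
Fix $\lambda$ as in Lemma (\ref{lambda}). Let $Q\subseteq M_k(A)$ be a C*-subalgebra with a unit of its own. A *-morphism $\varphi:Q\to M_l(B_\infty)$ is \emph{admissible} if
\[
E(\varphi(a))=E(a),\qquad[\varphi(p)]=\iota_*\kappa[p],\qquad\cl{\varphi(u)}=\iota_*\lambda\cl u
\]
for all elements $a$, projections $p$ and unitaries $u$ in matrix algebras over $Q$. The classes $[p]$ and $\cl u$ are computed over $A$.
\end{definition}

Admissibility is preserved by restriction and by conjugation by isometries. The third condition implies the analogous condition in $K_1$. When $u$ is an exponential, the third condition follows from the first.

\begin{lemma}\label{onD}
Let $D\subseteq M_k(A)$ be a nuclear C*-subalgebra with a unit, which satisfies the UCT, has finitely generated free $K$-theory, and maps injectively to every $M_k(A_x)$. Then there is an admissible map on $D$. Any two are unitarily equivalent in $M_l(B_\infty)$ for large $l$.
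\end{lemma}

\begin{proof}
For $d\neq0$, the function $E(d^*d)$ vanishes nowhere on $X$. By Lemma (\ref{tracial}), for $l>k$ there is a unitizably full $\zeta:D\to M_l(B^\infty)$ with $E\circ\zeta=E$. By part (3) of that lemma, $\zeta_*[p]=q_*\iota_*\kappa[p]$ for projections $p$ over $D$, and $\zeta_*=0$ on $K_1$. So $\zeta$ has a lift $\psi$, by Lemma (\ref{lifts}).

By Lemma (\ref{KJ}), the formulas
\[
[p]\mapsto\iota_*\kappa[p]-[\psi(p)],\qquad[u]\mapsto\iota_*\lambda\cl u-\cl{\psi(u)}
\]
define a graded morphism $K_*(D)\to K_*(J)$. The second formula is well defined because it vanishes on exponentials. By Lemma (\ref{lifts}), this morphism is $\delta(\varphi,\psi)$ for some lift $\varphi$. Then $\varphi$ is admissible.

Now let $\varphi,\psi:D\to M_l(B_\infty)$ be admissible, with $l>k$. By Lemma (\ref{tracial}), the maps $q\circ\varphi$ and $q\circ\psi$ are conjugate by a unitary $w$. The unitary $w\oplus w^*$ lifts. So, after doubling $l$, we may assume that $q\circ\varphi=q\circ\psi$. Then $\delta(\varphi,\psi)=0$ by Lemma (\ref{KJ}), and Lemma (\ref{lifts}) applies.
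\end{proof}

\begin{lemma}\label{onP}
If a $C$-subalgebra $P\subseteq A$ is a block, then there is a unital $C$-linear admissible map $P\to B_\infty$. It is unique up to unitary equivalence.
\end{lemma}

\begin{proof}
Write $eM_k(P)e=C\otimes D$. Since $P_x$ embeds in $A_x$, Lemma (\ref{onD}) applies to $D$. Since $e$ is full, there are columns $a_1,\dots,a_m\in eM_{k,1}(P)$ with $\sum_ia_i^*a_i=1$.

Let $\chi$ be admissible on $D$, and extend it to $C\otimes D$ by $\chi(g\otimes d)=g\chi(d)$. We check that the extension is admissible. It preserves $E$, which is $C$-linear. The $\Lambda S$-module $K_*(C\otimes D)$ is generated by $K_*(D)$, so the condition on $K_0$ follows from the linearity of $\chi_*$ and $\kappa$. For the same reason, the group $U_\infty(C\otimes D)$ is generated by exponentials, by $U_\infty(D)$, and by the unitaries $W_sp+1-p$, with $p$ a projection over $C\otimes D$. Only the last need to be checked, and
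\[
\cl{\chi(W_sp)}=s*[\chi(p)]=\iota_*(s*\kappa[p])=\iota_*\lambda\cl{W_sp}.
\]

The map $b\mapsto(a_iba_j^*)_{i,j}$ is conjugation by an isometry. Hence $\varphi'(b)=(\chi(a_iba_j^*))_{i,j}$ defines a $C$-linear admissible map on $P$. Since $\kappa[1]=[1]$, the unital map $\C1\to B_\infty$ is admissible too. Lemma (\ref{onD}) for the algebra $\C1$ then gives a column $v$ over $B_\infty$ with $v^*v=1$ and $vv^*=\varphi'(1)$. The map $v^*\varphi'(\cdot)v$ is as required.

Let $\varphi,\psi$ be two such maps. By Lemma (\ref{onD}) and $C$-linearity, there is a unitary matrix $w$ with $w\varphi(b)=\psi(b)w$ for all $b\in eM_k(P)e$. Here and below, matrices are padded with zeros. Set $u=\sum_i\psi(a_i)^*w\varphi(a_i)\in B_\infty$. For $b\in P$, we have $a_iba_j^*\in eM_k(P)e$, so
\[
u\varphi(b)=\sum_{i,j}\psi(a_i^*)\,w\,\varphi(a_iba_j^*)\varphi(a_j)=\sum_{i,j}\psi(a_i^*a_iba_j^*)\,w\,\varphi(a_j)=\psi(b)u .
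\]
The same manipulation gives $u^*u=uu^*=1$.
\end{proof}

\begin{theorem}\label{fields}
Let $A$ and $B$ be regular $C$-algebras. Every isomorphism $\kappa:K_*(A)\to K_*(B)$ of graded $\Lambda S$-modules which preserves $[1]$ and $E$ is induced by a $C$-linear *-isomorphism.
\end{theorem}

\begin{proof}
Let $(P_n)$ be an increasing sequence of blocks exhausting $A$. By Lemma (\ref{onP}), we can choose inductively unital $C$-linear admissible maps on the $P_n$, each extending the previous one. They define $\Phi:A\to B_\infty$. Every projection over $A$ is equivalent to one over some $P_n$, and every unitary over $A$ is the product of a unitary over some $P_n$ and an exponential. So $\Phi$ is admissible. Any two unital $C$-linear admissible maps on $A$ are unitarily equivalent on each $P_n$, and hence on $A$.

A reindexing $\eta^*$ commutes with $E$ and fixes $B$, so $\eta^*\circ\Phi$ is again unital, $C$-linear and admissible. By (T5), we may assume that $\Phi=\iota\circ\varphi$ for some $\varphi:A\to B$. This map is $C$-linear and preserves $E$. Since $\iota_*$ is injective on $K$-theory, $\varphi_*=\kappa$.

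In the same way, the pair $(\kappa^{-1},\lambda^{-1})$ gives $\psi:B\to A$. The induced map $\psi_\infty:B_\infty\to A_\infty$ preserves $E$, so it acts on $L$, and $\psi_\infty\circ\iota=\iota\circ\psi$. For a unitary $u$ over $A$, we get
\[
\cl{\iota\psi\varphi(u)}=(\psi_\infty)_*\iota_*\lambda\cl u=\iota_*\lambda^{-1}\lambda\cl u=\iota_*\cl u,
\]
and likewise on $K_0$. So $\iota\circ\psi\circ\varphi$ and $\iota$ are both admissible for the pair $(\id,\id)$, and hence unitarily equivalent. This means that $\psi\circ\varphi$ is approximately inner, and by symmetry so is $\varphi\circ\psi$. Elliott's intertwining argument \cite[Corollary 2.3.4]{RordamBook} gives a *-isomorphism approximately unitarily equivalent to $\varphi$. It is $C$-linear and induces $\kappa$.
\end{proof}

\section{The isomorphism problem}

Let $A=C^*(G,\sigma)$ and $B=C^*(H,\rho)$, where $G$ and $H$ are countable Abelian groups. We denote the forms of the multipliers by $\theta$ and $\eta$, and their symmetrizers by $S$ and $T$.

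\begin{definition}
Suppose that $S$ and $T$ are torsion-free. A \emph{similarity} from $A$ to $B$ consists of a group isomorphism $f:S\to T$ and a graded group isomorphism $\kappa:K_*(A)\to K_*(B)$ such that:
\begin{enumerate}
\item $\kappa(s\cdot y)=f(s)\cdot\kappa(y)$ for all $s\in S$ and $y\in K_*(A)$,
\item $\tau\circ\kappa=c\tau$ on $K_0(A)$, for some $c>0$.
\end{enumerate}
It is \emph{unital} if $\kappa[1]=[1]$, in which case $c=1$.
\end{definition}

The type I case requires the following known fact \cite[Theorem 0.1]{Chirvasitu}.

\begin{lemma}\label{flat}
Two projectively flat Hermitian vector bundles over a torus, with the same rank and the same first Chern class, are isomorphic.
\end{lemma}

\begin{proof}
The bundles $\mathcal E,\mathcal E'$ carry unitary connections whose curvatures are the same scalar $2$-form. Then $\operatorname{Hom}(\mathcal E,\mathcal E')$ is flat. As the fundamental group is Abelian, it contains a parallel line bundle $\mathcal L$, which is flat and thus topologically trivial. The nonzero parallel map $\mathcal L\otimes\mathcal E\to\mathcal E'$ yields nonzero parallel summands of $\mathcal E$ and $\mathcal E'$ which are isomorphic as bundles. We conclude by induction, applied to their orthogonal complements.
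\end{proof}

We can now state and prove our main result.

\begin{theorem}\label{main}
Let $A=C^*(G,\sigma)$ and $B=C^*(H,\rho)$ be twisted group C*-algebras of countable Abelian groups, with symmetrizers $S$ and $T$.
\begin{enumerate}
\item $A$ and $B$ are *-isomorphic if and only if $S_\tor$ and $T_\tor$ have the same cardinality and there is a unital similarity from $A^0$ to $B^0$.
\item $A$ and $B$ are Morita equivalent if and only if $S_\tor$ and $T_\tor$ have the same cardinality and there is a similarity from $A^0$ to $B^0$.
\item If $S$ and $T$ are torsion-free, so that $A^0=A$ and $B^0=B$, then every unital similarity $(f,\kappa)$ is induced by a *-isomorphism sending $W_s$ to $W_{f(s)}$ for all $s\in S$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Proposition (\ref{torsion}), the space of connected components of the spectrum of the center of $A$ is $\widehat{S_\tor}$, and the restriction of $A$ to each component is $A^0$. This space is finite or a Cantor set, so it is classified by the cardinality of $S_\tor$. It therefore suffices to treat the case where $S$ and $T$ are torsion-free.

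Suppose that $A\cong pM_n(B)p$ for a full projection $p$. This gives an isomorphism $\kappa$ of $K$-groups and an isomorphism $C^*(S)\to C^*(T)$ of centers. The map $s\mapsto W_s$ identifies $S$ with the group of connected components of the unitary group of $C^*(S)$. So we obtain an isomorphism $f:S\to T$. The action of a central unitary on $K$-theory depends only on its component, whence $\kappa(s\cdot y)=f(s)\cdot\kappa(y)$. By Proposition (\ref{fibers}), $\tau\circ\kappa=\tau(p)\tau$. Thus $(f,\kappa)$ is a similarity, which is unital if $n=1$ and $p=1$.

Conversely, let $(f,\kappa)$ be a similarity, and identify $T$ with $S$ through $f$. The group $\tau(K_0(A))$ is dense if $G/S$ is infinite, by Theorem (\ref{structure}). It is discrete otherwise, since the fibers are then matrix algebras. So $G/S$ and $H/S$ are both infinite or both finite.

Assume that they are infinite. If $\kappa$ is unital, we apply Theorems (\ref{structure}) and (\ref{fields}). In general $\kappa[1]$ has positive trace, so by (T1) it is the class of a nonzero projection $p\in M_n(B)$. The full corner $pM_n(B)p$ is regular, and it is isomorphic to $A$ by Theorem (\ref{fields}).

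Assume now that they are finite. In Lemma (\ref{block}) we have $D=\C$, since $D$ is Morita equivalent to a fiber. So $A$ and $B$ are both Morita equivalent to $C$. It remains to realize a unital $\kappa$.

By the proof of that lemma, $A$ is the algebra of endomorphisms of a vector bundle $\mathcal E$ over $X$. This bundle is pulled back from a bundle $\mathcal E_0$ over a torus $\widehat{S_0}$, whose algebra of endomorphisms is $C^*(F_0,\sigma)$. Let $\pi$ be the irreducible representation of $C^*(F_0,\sigma)$ over the trivial character. The representations $\pi\circ\gamma_\chi$ trivialize the pullback of $\operatorname{End}\mathcal E_0$ to the finite cover $\widehat{F_0}\to\widehat{S_0}$, and deck transformations act by constant automorphisms. Hence $\mathcal E_0$ is projectively flat. The same holds for the bundle $\mathcal E'$ associated with $B$.

Identify $K_*(A)$ and $K_*(B)$ with $K^*(X)=\Lambda S$. Then $\kappa$ is multiplication by an invertible $\xi\in K^0(X)$ with $\xi[\mathcal E]=[\mathcal E']$. So $\xi$ has rank $1$, and the two bundles have the same rank. The bundles, the class $\xi$ and this equation all descend to a torus $\widehat{S_1}$, for a large finitely generated $S_1\subseteq S$. On that torus, $\mathcal E\otimes\det\xi$ and $\mathcal E'$ are projectively flat and have the same first Chern class. They are isomorphic by Lemma (\ref{flat}), which gives a $C$-linear *-isomorphism $A\to B$. The induced module map agrees with $\kappa$ on $[\mathcal E]$. This class has nonzero rank, so it is not a zero divisor in $\Lambda S$, and the two maps coincide.
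\end{proof}

By Theorem (\ref{Ktheory}), the criterion can be expressed through the multipliers alone.

\begin{corollary}\label{explicit}
Let $G$ and $H$ be torsion-free. The following assertions are equivalent:
\begin{enumerate}
\item The noncommutative solenoids $A$ and $B$ are *-isomorphic.
\item There is a graded group isomorphism $\kappa:\K(G,\theta)\to\K(H,\eta)$ which fixes $1$, preserves degree zero parts, maps $S$ onto $T$, and satisfies $\kappa(s\wedge y)=\kappa(s)\wedge\kappa(y)$ for all $s\in S$ and $y\in\K(G,\theta)$.
\end{enumerate}
\end{corollary}

\begin{proof}
A unital similarity satisfies $f(s)=\kappa(s\wedge1)=\kappa(s)$, so (2) describes exactly the unital similarities.
\end{proof}

This applies to all noncommutative tori, and to all the algebras of Example (\ref{solenoid}). In rank two it takes a simpler form. We regard $\theta$ as a group morphism $\Lambda^2G\to\R/\Z$.

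\begin{corollary}\label{ranktwo}
Let $G$ and $H$ be torsion-free of rank two.
\begin{enumerate}
\item If $S\neq0$, then $A\cong B$ if and only if there is an isomorphism $g:G\to H$ with $\eta\circ\Lambda^2g=\theta$.
\item If $S=0$, then $A\cong B$ if and only if $T=0$, $G\cong H$, and there is an isomorphism $h:\Lambda^2G\to\Lambda^2H$ with $\eta\circ h=\theta$.
\end{enumerate}
\end{corollary}

\begin{proof}
The odd part of $\K(G,\theta)$ is $G$. Its even part is
\[
\K_0(G,\theta)=\{t+w:\ t\in\R,\ w\in\Lambda^2G,\ t\equiv\theta(w)\bmod\Z\}.
\]
The isomorphisms of even parts which preserve $1$ and the trace are the maps $t+w\mapsto t+h(w)$, with $h$ as in (2). This proves (2). Suppose that $0\neq s\in S$, and let $g$ be the odd part of a map $\kappa$ as in Corollary (\ref{explicit}). Then $h(s\wedge y)=g(s)\wedge g(y)$ for all $y\in G$. Since $\Lambda^2G$ has rank one, $h=\Lambda^2g$. The converse in (1) is clear.
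\end{proof}

\begin{remark}
Take $G=\Q_N^2$ and $H=\Q_M^2$, so that $\theta$ and $\eta$ are characters of $\Q_N$ and $\Q_M$. Both cases of Corollary (\ref{ranktwo}) then say that $A\cong B$ if and only if $\Q_N=\Q_M$ and $\theta=\eta(u\,\cdot)$ for a unit $u$ of this ring. This is the case classified in \cite{LP}. Here a nonzero symmetrizer has finite index and is isomorphic to $G$. So $A$ and $B$ are Morita equivalent if and only if $\Q_N=\Q_M$ and either both are nonsimple, or both are simple and some isomorphism $\K_0(G,\theta)\to\K_0(H,\eta)$ multiplies the trace by a positive constant. Composite $N$ and aperiodic rational multipliers are included.
\end{remark}

\begin{corollary}\label{circle}
Two noncommutative tori with center $C(\T)$ are *-isomorphic if and only if their simple quotients are *-isomorphic.
\end{corollary}

\begin{proof}
Let $S=\Z s$. By Lemma (\ref{block}), $K_*(A)=\Lambda S\otimes K_*(D)$ for a simple noncommutative torus $D$. Write $[1_A]=y_0+s\cdot y_1$ with $y_i\in K_i(D)$. The simple quotients of $A$ have $K$-theory $K_*(D)$ and unit $y_0$. If they are isomorphic to those of $B$, we can identify $K_*(B)$ with the same module, preserving traces, so that $[1_B]=y_0+s\cdot y_1'$.

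Write $y_0=ny$ with $y$ primitive. Both units are primitive by Theorem (\ref{Ktheory}), so $y_1$ and $y_1'$ have order $n$ modulo $nK_1(D)$. The group $K_1(D)$ is zero or free of rank at least two, so one of its automorphisms takes $y_1$ to $y_1'+nz$ for some $z$. Compose it with the module automorphism which sends $y$ to $y-s\cdot z$ and fixes $K_1(D)$ and a complement of $\Z y$ in $K_0(D)$. The result is a unital similarity. The converse is clear.
\end{proof}

For larger centers, the module structure carries more information. Our last result answers the question recorded in \cite[Section 1]{EL}.

\begin{theorem}\label{opposite}
Let $p\geq3$ be an integer, and let $1,\alpha_1,\alpha_2,\alpha_3\in\R$ be linearly independent over $\Q$. Let $\Theta$ be the alternating form on $\Z^6$, with basis $a_1,a_2,a_3,b_1,b_2,b_3$, given by $\Theta(a_i,a_j)=0$, $\Theta(a_i,b_j)=\delta_{ij}/p$ and
\[
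\Theta(b_2,b_3)=\alpha_1,\qquad\Theta(b_3,b_1)=\alpha_2,\qquad\Theta(b_1,b_2)=\alpha_3 .
\]
Then the noncommutative torus $A_\Theta$ is not *-isomorphic to its opposite algebra.
\end{theorem}

\begin{proof}
Write $A(\alpha)=A_\Theta$. The opposite algebra is $A_{-\Theta}$, which the substitution $a_i\mapsto-a_i$ identifies with $A(-\alpha)$. For both algebras, the symmetrizer has basis $s_i=pa_i$.

Identify the $K$-theory of each algebra with $\Lambda\Z^6$ through $\exp(-\partial_\Theta)\circ\ch$, for the corresponding form $\Theta$. The trace of a monomial is then its Pfaffian. Let $\partial_i$ be contraction with the $b_i$-coordinate, which is the functional $\Theta(s_i,\cdot)$. It commutes with $\partial_\Theta$, and $\partial_\Theta(s_i\wedge y)=\partial_iy+s_i\wedge\partial_\Theta y$. So for both algebras the module structure is
\[
s_i\cdot y=p\,a_i\wedge y-\partial_iy .
\]
In particular $s_i\cdot1=pa_i$, and $\Omega=s_1s_2s_3$ acts modulo $p$ as $-\partial_1\partial_2\partial_3$.

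Set $y_i=a_i\wedge b_1\wedge b_2\wedge b_3$ and $\Gamma=\Q+\sum_i\Z\alpha_i$. Then $\Omega\cdot y_i\equiv-a_i$ modulo $p$, and the trace of $y_i$ in $A(\pm\alpha)$ is $\pm\alpha_i/p$. For every other even monomial $y$, the degree one part of $\Omega\cdot y$ vanishes modulo $p$, and the trace of $y$ lies in $\Gamma$.

Suppose that $(f,\kappa)$ is a unital similarity from $A(\alpha)$ to $A(-\alpha)$. Write $f(s_i)=\sum_jf_{ij}s_j$ and $\varepsilon=\det f=\pm1$. From $s_i\cdot1=pa_i$ we get $\kappa(a_i)=\sum_jf_{ij}a_j$. Let $n_{ij}$ be the coefficient of $y_j$ in $\kappa(y_i)$. Comparing traces modulo $\Gamma$ gives $n_{ij}\equiv-\delta_{ij}$ modulo $p$. Applying $\kappa$ to $\Omega\cdot y_i\equiv-a_i$ gives
\[
\varepsilon\,\Omega\cdot\kappa(y_i)\equiv-\sum_jf_{ij}a_j\pmod p .
\]
Taking degree one parts, we find $f_{ij}\equiv\varepsilon n_{ij}\equiv-\varepsilon\delta_{ij}$. Therefore $\varepsilon=\det f\equiv(-\varepsilon)^3=-\varepsilon$ modulo $p$, which is impossible for $p\geq3$. We conclude by Theorem (\ref{main}).
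\end{proof}

The two algebras of Theorem (\ref{opposite}) have the same center and the same Elliott invariant, since they are opposite to each other. Their simple quotients are also opposite to each other, and hence isomorphic by Theorem (\ref{main}). The action of the symmetrizer on $K$-theory therefore cannot be omitted from our classification, even for noncommutative tori.

\end{document}
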